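\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\LL{{\mathbb L}}
\def\A{{\mathcal A}}
\def\G{{\mathcal G}}
\def\M{{\mathcal M}}
\def\K{{\mathcal K}}
\def\RR{{\mathcal R}}
\def\EE{{\mathcal E}}
\def\sP{{\mathsf P}}
\def\sT{{\mathsf T}}
\def\sk{{\mathsf k}}
\def\tP{\tilde P}
\def\tE{\tilde E}
\def\eps{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}

\title{Exact tail asymptotics for the self-intersection local times of simple random walk in $\Z^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute, up to a factor $1+o(1)$, the probability that the self-intersection local times of an $n$-step simple random walk in dimension 3 exceed $ny$, for every $y$ above the typical value. Previous results concern the logarithm of this probability. More generally, we treat every excess $\xi$ over the mean with $\sqrt n(\log n)^{3/2}\ll\xi\le n^{2-\eps}$. As an application, we find the asymptotic size of each level set of the local times of the conditioned walk, and show that its range shrinks.
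\end{abstract}

{\em Keywords and phrases}: self-intersection local times, random walk, Laplace method.

{\em AMS subject classification numbers}: 60F10, 60G50, 60J55.

{\em Running head}: Exact asymptotics for self-intersections in $d=3$.

\section{Introduction}

We study the upper tail of the self-intersection local times (SILT) of the simple random walk $\{S_i,i\ge0\}$ on $\Z^3$. Write $P_0$ for the law of the walk started at the origin, and $l_n(x)$ for the number of times $0\le i<n$ with $S_i=x$. The SILT is
\[
\Sigma_n^2=\sum_{x\in\Z^3}l_n^2(x).
\]
If $G=E_0[l_\infty(0)]$, then $\Sigma_n^2/n$ converges to $m:=2G-1$.

Asselah \cite{A08} proved that for $y$ large
\begin{equation}\label{old}
\exp(-Cy^{2/3}n^{1/3})\le P_0(\Sigma_n^2>ny)\le\exp(-cy^{1/3}n^{1/3}).
\end{equation}
He also showed that the sites visited more than a power of $\log n$ play no role in this event, and asked whether the range shrinks on it. He sharpened these estimates in \cite{A10}. The exponential rate was identified by Chen \cite[Theorem 8.4.2]{Chen}, for large and for moderate deviations. To state it, let $Q$ be the positive radial solution in $H^1(\R^3)$ of $-\Delta Q+Q=Q^3$, which is unique by \cite{Kwong}, and set
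\begin{equation}\label{lambda}
N=\|Q\|_2^2,\qquad \lambda=\lambda(n,\xi)=\Big(\frac{N\xi}{4}\Big)^{2/3}n^{-1/3}.
\end{equation}
Chen's result then reads $P_0(\Sigma_n^2\ge mn+\xi)=\exp(-\lambda/2+o(\lambda))$. Other powers of the local times are treated in \cite{BK,Laurent,CLM}, and \cite{Konig} is a survey. To our knowledge, all available results in this regime leave a factor $e^{o(\lambda)}$ undetermined.

Here we determine this factor. Let $\kappa_0\ge\kappa_1\ge\dots>0$ be the eigenvalues of the Hilbert--Schmidt operator $\K=Q(1-\Delta)^{-1}Q$ on $L^2(\R^3)$. It is known that $L_+=1-\Delta-3Q^2$ has exactly one negative eigenvalue, and that its kernel is spanned by the $\partial_iQ$ (see \cite{Wein,Kwong,CGNT}). Thus
\[
\kappa_0=1,\qquad\kappa_1=\kappa_2=\kappa_3=\tfrac13,\qquad\kappa_4<\tfrac13,
\]
and the following constants are positive and finite:
\begin{equation}\label{constA}
D=\prod_{j\ge4}e^{-\kappa_j}\sqrt{\frac{1-\kappa_j}{1-3\kappa_j}},\qquad
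A=\frac{\|Q\|_1^2\,\|\nabla(Q^2)\|_2^3}{432\,\pi^2N^{5/2}}\;e^{-2-N/(4\pi)}\,D .
\end{equation}

\begin{proposition}\label{main}
For every $y>m$, as $n\to\infty$,
\begin{equation}\label{main1}
P_0(\Sigma_n^2\ge ny)\sim A\lambda e^{-\lambda/2},\qquad\text{with}\quad\lambda=\Big(\frac{N(y-m)}4\Big)^{2/3}n^{1/3}.
\end{equation}
More generally, there are real numbers $c_1,c_2,\dots$ with the following property. Let $k\ge0$ be an integer, and let $\xi=\xi_n>0$ be such that $\lambda$ in \eqref{lambda} satisfies $\lambda/\log n\to\infty$ and $\lambda^{k+2}/n^{k+1}\to0$. Then
\begin{equation}\label{main2}
P_0(\Sigma_n^2\ge mn+\xi)\sim A\lambda\exp\Big(-\frac\lambda2-\lambda\sum_{j=1}^kc_j\Big(\frac\lambda n\Big)^j\Big).
\end{equation}
\end{proposition}

\begin{remark}
Formula \eqref{main2} covers $\sqrt n(\log n)^{3/2}\ll\xi\le n^{2-\eps}$ for any $\eps>0$. We find $c_1=\|\Delta Q\|_2^2/(180N)>0$, so that in this range $A\lambda e^{-\lambda/2}$ is an equivalent if and only if $\xi=o(n^{5/4})$. We do not treat the two edges $\lambda=O(\log n)$ and $\xi=n^{2-o(1)}$. At the first one, we expect the Gaussian fluctuations of $\Sigma_n^2$ to change the formula. Note that \eqref{main2} is insensitive to bounded changes of $n$ and $\xi$, so it also holds with the conventions of \cite{A08}.
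\end{remark}

The factor $\lambda$ has a simple explanation. The walk is localized on a scale $R$ with $n/R^2\sim\lambda$. Its occupation measure determines the center of localization with precision $R/\sqrt\lambda$, so about $\lambda^{3/2}$ centers contribute separately. Each of them comes with the usual factor $\lambda^{-1/2}$ of a tail probability.

The proof is a Laplace method. Such methods were developed in \cite{Bolt,KT,BDT} for smooth functionals of the empirical measure of a fixed process. Our functional is not smooth: its rescaled mean diverges, and its exponential moments are governed by a collapse of the walk on a few sites. The main point is to show that, under a tilted law, its quadratic part is close to a quadratic form in finitely many additive functionals, for all moments up to an order proportional to $\lambda$. For this we use a Tanaka formula for intersection local times, in the spirit of Rosen and Yor (see \cite{Yor}), run in both directions of time as in Lyons and Zheng \cite{LZ}. The treatment of the center, and the determinant $D$, follow the non-rigorous computations of Cardy \cite{Cardy} and Br\'ezin and Parisi \cite{BP} for the density of states in a white noise potential. Limit shapes for related Brownian functionals are obtained in \cite{BKM} and, recently, in \cite{Park}.

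As an application, we describe the level sets of the local times. For $u\ge0$, let $\ell(u)$ be the sum of a Poisson number, of mean $u/G$, of independent geometric variables on $\{1,2,\dots\}$ of mean $G$. This is the occupation time of a site by random interlacements.

\begin{proposition}\label{levels}
Fix $y>m$, and put $u(z)=(y-m)Q^2(z)/4$. Under $P_0(\,\cdot\,|\,\Sigma_n^2\ge ny)$, for each $j\ge1$, in probability,
\[
\frac1n\big|\{x:l_n(x)=j\}\big|\longrightarrow\alpha_j:=\frac4{N(y-m)}\int_{\R^3}P\big(\ell(u(z))=j\big)\,dz>0.
\]
Moreover $\sum_jj^2\alpha_j=y$, and for any $K_n\to\infty$ the sites visited more than $K_n$ times contribute $o(n)$ to $\Sigma_n^2$, in conditional probability. The size of the range, divided by $n$, converges in conditional probability to
\[
\frac4{N(y-m)}\int_{\R^3}\big(1-e^{-u(z)/G}\big)\,dz<\frac1G .
\]
\end{proposition}

Since $1/G$ is the limit without conditioning, the question of \cite{A08} on the range has a positive answer for every $y>m$.

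Proposition \ref{main} is proved in Section \ref{sec-main}, and Proposition \ref{levels} in Section \ref{sec-levels}. The Appendix contains the construction of the tilt, and the estimates on additive functionals that we use.

\section{Proof of Proposition \ref{main}}\label{sec-main}

We use the classical facts that $\|Q\|_4^4=4N$, that $Q(z)\asymp e^{-|z|}/(1+|z|)$, and that each derivative of $Q$ is bounded by a multiple of $Q$. Set
\[
f_0=Q/\sqrt N,\quad\omega_0=f_0^2,\quad s=\|\omega_0\|_2^2=4/N,\quad\mu=N/12,\quad\gamma=\|\partial_1\omega_0\|_2^2 .
\]
Thus $2\mu\omega_0=Q^2/6$ and $2\mu s=2/3$. Let $\{e_j\}$ be an orthonormal eigenbasis of $\K$, with $e_0=\omega_0/\sqrt s$ and $e_i=\partial_i\omega_0/\sqrt\gamma$ for $i=1,2,3$. Each $e_j$ is continuous and bounded by a multiple of $Q$. Constants $c,C$ may change from line to line.

\medskip\noindent{\bf Scaling.} For a large $R$, chosen below, let $\LL$ be a translate of $R^{-1}\Z^3$. All our estimates are uniform in the translate. We consider walks $\{X_i\}$ on $\LL$, with $X_i=S_i/R$ under $P_0$. The product $\ip{\cdot,\cdot}$ and the norms $\|\cdot\|_p$ and $\|\cdot\|=\|\cdot\|_2$ refer to $R^{-3}$ times the counting measure, and $\delta_z=R^31_{\{z\}}$. For the six unit vectors $e$ put $\nabla_ew=R(w(\cdot+e/R)-w)$. Let $\sP w=\frac16\sum_ew(\cdot+e/R)$, and
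\[
\Delta_R=6R^2(\sP-1),\qquad\|\nabla w\|^2=-\ip{w,\Delta_Rw},\qquad\|w\|_{H^1}^2=\|w\|^2+\|\nabla w\|^2 .
\]
For $1\le M\le R$, let $g_M=(M^2-\Delta_R)^{-1}$. We identify convolution operators with their kernels. With $|z|_R=|z|+1/R$ and $\sk_M(z)=e^{-cM|z|}|z|_R^{-2}$, we have
\begin{gather}
0\le g_M\le C|z|_R\,\sk_M,\qquad|\nabla_eg_M|\le C\sk_M,\label{green1}\\
|h|\le C\ \text{ and }\ |\nabla h|\le C/|z|_R\quad\text{for }h=g_M*g_M\text{ and }h=\nabla_e(g_M*g_M),\label{green2}\\
12g_M(0)-R=mR-3M/\pi+o(1)\quad\text{as }R\to\infty,\ M\text{ fixed}.\label{green3}
\end{gather}
The first two lines follow by integrating the standard bounds on the heat kernel $e^{t\Delta_R}$ and its differences (see \cite[Chapter 2]{LL}) against $e^{-M^2t}dt$ and $te^{-M^2t}dt$. Here a first difference gains a factor $|z|_R/t$. For the third line, $g_0(0)=RG/6$, and by Fourier inversion $g_0(0)-g_M(0)\to M/(4\pi)$.

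\medskip\noindent{\bf The tilt.} Put $K=2k+2$. Lemma \ref{ground} provides a positive function $f$, close to $f_0$, such that with
\[
Z=\ip{f,\sP f},\qquad\omega=f\,\sP f/Z,\qquad\mu_R=\mu Z,\qquad v=R^2\log(\sP f/f),
\]
we have
\begin{equation}\label{EL}
v=\tfrac16-2\mu_R\omega+h_R,\qquad\|h_R\|_\infty=O(1/R),\qquad\ip{h_R^2,\omega}=O(R^{-2K}).
\end{equation}
We choose $R$ so that $\xi=n^2R^{-3}\int\omega^2$, where $\omega$ is normalized on $\R^3$, and we put $b=n/R^2$. Then $b\sim\lambda$, so that $b/\log n\to\infty$ and $bR^{-K}\to0$. In particular $R$ exceeds a power of $n$. By Poisson summation, the lattice sums and the integrals of $f\sP f$, $\omega^2$, $v\omega$ and $e_i\omega$ ($i\le3$) differ by $o(1/n)$, and we use them interchangeably.

By Lemma \ref{ground}, both $\lambda/n=R^{-2}(\|\omega\|^2/s)^{2/3}$ and $\ip{v,\omega}$ have expansions in powers of $R^{-2}$. Inverting the first one defines numbers $c_j$ such that
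\begin{equation}\label{series}
b\ip{v,\omega}=-\frac\lambda2-\lambda\sum_{j=1}^kc_j(\lambda/n)^j+o(1).
\end{equation}

Let $\tP$ be the law of the two-sided stationary chain with transition operator $\tilde\sP u=\sP(fu)/\sP f$. It is reversible, with invariant density $\omega$. Define
\begin{gather*}
\rho=\frac1n\sum_{0\le i<n}\delta_{X_i},\qquad\phi=\sqrt b\,(\rho-\omega),\\
L=-\frac{\sqrt b}{\mu_R}\ip{v,\phi},\qquad W=\|\phi\|^2-mR,\qquad\zeta=\frac{\sqrt b}{\mu_R}\ip{h_R,\phi}.
\end{gather*}
Since $b\|\rho\|^2=R\Sigma_n^2/n$, our event is
\begin{equation}\label{event}
\A:=\{\Sigma_n^2\ge mn+\xi\}=\{b\|\rho\|^2-mR\ge b\|\omega\|^2+o(1)\}=\{L+W+\zeta\ge o(1)\},
\end{equation}
where $o(1)$ is deterministic. Put $\phi_j=\ip{e_j,\phi}$ for $j\ge1$, and $\phi_0=L/(2\sqrt{bs})$. By \eqref{EL}, $\phi_0$ is the product of $\phi$ with a function which converges uniformly to $e_0$.

The limit of $\phi$ under $\tP$ is the following Gaussian field (Lemmas \ref{tilted} and \ref{local}). Let $\phi^\infty_j$, $j\ge1$, be independent centered Gaussian variables, with
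\begin{equation}\label{field}
E[(\phi_j^\infty)^2]=\frac{\kappa_j}{\mu(1-\kappa_j)},\qquad\text{and set}\quad\ip{h,\phi^\infty}=\sum_{j\ge1}\ip{h-\ip{h,\omega_0},e_j}\,\phi_j^\infty .
\end{equation}
In particular $\phi_0^\infty:=\ip{e_0,\phi^\infty}=-\sqrt s\sum_{j\ge4}(\int e_j)\,\phi_j^\infty$.

In Section \ref{sec-loc} we show that on $\A$ the density $\rho$ is close to a translate of $\omega_0$. In Section \ref{sec-ren} we approximate $W$. In Section \ref{sec-lap} we put the two together.

\subsection{Localization}\label{sec-loc}

For $a\in\R^3$, let
\[
\G_a(\delta)=\big\{\|g_1(\rho-\omega_0(\cdot-a))\|\le\delta,\ \ |X_0-a|\le\delta b,\ \ |X_n-a|\le\delta b\big\}.
\]
On this event, $|\ip{h,\rho-\omega_0(\cdot-a)}|\le\delta\|(1-\Delta_R)h\|$ for every $h$.

\begin{lemma}\label{loc}
For every $\delta>0$ there is $\eta>0$ such that, for $n$ large,
\[
P_0\Big(\A\setminus\bigcup_a\G_a(\delta)\Big)\le e^{-(1/2+\eta)b}.
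\]
\end{lemma}

\begin{proof}
Call an event negligible if its probability is $O(e^{-b})$. Note that powers of $n$ are $e^{o(b)}$.

\medskip\noindent{\bf Step 1.} We write a Tanaka formula. Consider a nearest neighbor chain with transition operator $1+\mathcal L/(6R^2)$, and let $\varpi$ be either $0$ or $\omega$. Put $g=g_M$ and $u_j=\sum_{0\le i\le j}g(\delta_{X_i}-\varpi)$. Summing $u_j(X_{j+1})-u_j(X_j)$ over $j<n$ gives
\begin{equation}\label{tanaka}
u_{n-1}(X_n)-\sum_{j<n}\big(g(0)-g\varpi(X_j)\big)=\frac1{6R^2}\sum_{j<n}\mathcal Lu_j(X_j)+n\M .
\end{equation}
Here $\M$ is a sum of martingale increments, and the $j$-th one is bounded by the predictable quantity $d_j=\frac2{nR}\max_e|\nabla_eu_j(X_j)|$.

Take now $\mathcal L=\Delta_R$ and $\varpi=0$. As $\Delta_Rg=M^2g-\delta_0$, \eqref{tanaka} becomes
\[
b\|\rho\|^2=bM^2\ip{\rho,g\rho}+12g(0)-R+M^2g(0)R^{-2}-12g\rho(X_n)+12\M .
\]
By \eqref{green3}, for $n$ large,
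\begin{equation}\label{free}
b\|\rho\|^2-mR\le bM^2\ip{\rho,g_M\rho}+12\M .
\end{equation}

\medskip\noindent{\bf Step 2.} We show that for $\eta>0$ and $M$ large, $\{\M>\eta b\}$ is negligible. Let $\Theta=\sup_z\sk_0\rho(z)$. Hardy's inequality on $\Z^3$ and Lemma \ref{FK} give $E_0e^{cb\,\sk_0\rho(z)}\le Cn^{3/2}$ for each $z$. Only the sites with $|z|\le2n$ matter, so $E_0e^{cb\Theta}\le n^C$. Hence $\{\Theta>K_0\}$ is negligible for some constant $K_0$. By \eqref{green1},
\[
\sum_jd_j^2\le Cb\,\Theta\,\ip{\rho,\sk_M\rho}.
\]
By Azuma's inequality, it suffices to show that $\{\ip{\rho,\sk_M\rho}>2\eps\}$ is negligible for any $\eps>0$ and $M$ large.

As in \cite{A08,Chen}, we cut the path into pieces. Write $\rho=\rho_1+\dots+\rho_r$, according to $r$ time intervals of equal length up to rounding. The variables $\Theta_i=\sup\sk_0\rho_i$ are independent, and satisfy $E_0e^{cb\Theta_i}\le n^C$. Thus, for $r$ large and independent of $M$, outside a negligible event
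\[
\sum_i\ip{\rho_i,\sk_M\rho_i}\le\frac2r\sum_i\Theta_i\le\eps .
\]
For $i<j$, condition on the path before the $j$-th interval, and put $V=\sk_M\rho_i$. On $\{\Theta_i\le K_0\}$ we have $\|V\|_\infty\le K_0$ and $\|V\|_1\le C/M$, so that $\|V\|_{3/2}\le CM^{-2/3}$. By Sobolev's inequality and Lemma \ref{FK} applied to $cM^{2/3}V$,
\[
P_0\big(\ip{\rho_j,\sk_M\rho_i}>\eps r^{-2},\ \Theta_i\le K_0\big)\le Cn^{3/2}\exp(-cM^{2/3}\eps r^{-2}b).
\]
This proves the claim.

\medskip\noindent{\bf Step 3.} Let $\Gamma$ be the positive square root of $M^2(g_M-g_{M^3})$. Then $0\le\Gamma\le1$, and $\|\Gamma\delta_0\|$ is bounded in $R$. By \eqref{green1}, $M^2\ip{\rho,g_{M^3}\rho}\le C\Theta/M$. Given $\eta>0$, \eqref{event}, \eqref{free} and Step 2 therefore show that for $M$ large
\[
\|\Gamma\rho\|\ge\sqrt s-\eta\quad\text{on $\A$, outside a negligible event.}
\]
We now use Maurey's sampling argument. If $z_1,\dots,z_r$ are drawn independently from $\rho$, then $h=\frac1r\sum\Gamma\delta_{z_i}$ is at mean square distance at most $\|\Gamma\delta_0\|^2/r$ from $\Gamma\rho$. So there is a deterministic set of at most $n^{C(M,\eta)}$ functions $h$, one of which is within $\eta$ of $\Gamma\rho$. We keep those with $\|h\|\ge\sqrt s-2\eta$, and put $\hat h=h/\|h\|$ and $V_h=2\mu\sqrt s\,\Gamma\hat h$. This potential is bounded, and Lemma \ref{FK} gives
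\begin{equation}\label{net}
P_0(\|\Gamma\rho-h\|\le\eta)\le Cn^{3/2}\exp\Big(-b\big[2\mu\sqrt s(\|h\|-\eta)-\Lambda_R(V_h)^+\big]\Big),
\end{equation}
where $\Lambda_R(V)$ is the top of the spectrum of $\frac16\Delta_R+V$.

Let $\Lambda(V)$ be the same quantity on $\R^3$. We use the following consequence of \cite[Theorems 2.1 and 2.2, Remark 2.3]{CFL}: if $\|V\|_2\le\|2\mu\omega_0\|_2=2\mu\sqrt s$, then $\Lambda(V)\le1/6$, and the $L^2$ distance from $V$ to the translates of $2\mu\omega_0$ tends to $0$ as $\Lambda(V)\to1/6$.

Uniformly over lattice potentials with $\|V\|\le2\mu\sqrt s$, extended as step functions, we have $\Lambda_R(V)\le\Lambda(V)+o(1)$. Indeed, $\ip{V,w^2}\le C\|\nabla w\|^{3/2}$ when $\|w\|=1$, so almost optimal test functions are bounded in $H^1$. Multilinear interpolation does not increase their energy, and changes them by $o(1)$ in $L^2\cap L^4$.

Fix $\delta_1>0$. There is thus $\eta_1=\eta_1(\delta_1)>0$ such that the bracket in \eqref{net} is at least $1/2+\eta_1-C\eta$, unless
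\[
\|h\|\le\sqrt s+\delta_1\quad\text{and}\quad\|\Gamma\hat h-e_0(\cdot-a)\|\le\delta_1\ \text{ for some }a .
\]
We choose $\eta$ much smaller than $\eta_1$ and $\delta_1$, and discard the other $h$ by a union bound. For the remaining ones, $\|\hat h-\Gamma\hat h\|^2\le1-\|\Gamma\hat h\|^2\le C\delta_1$. Hence $\|\Gamma\rho-\omega_0(\cdot-a)\|\le C\sqrt{\delta_1}$. Also $\|g_1(1-\Gamma)\rho\|\le\|g_1(1-\Gamma)\delta_0\|$, and by Fourier inversion this tends to $0$ as $M\to\infty$, uniformly in $R$. We have obtained the first condition in $\G_a(\delta')$, for $\delta'$ as small as we wish.

\medskip\noindent{\bf Step 4.} Given $\eps>0$, if $\delta'$ is small, this condition forces the walk to spend less than $\eps n$ steps outside a ball $B(a,r(\eps))$. So it visits this ball during the first and during the last $\eps n$ steps. By Azuma's maximal inequality, a displacement $\delta b/2$ within $\eps n$ steps has probability at most $C\exp(-c\delta^2b/\eps)$. This is negligible for $\eps$ small.
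\end{proof}

\subsection{Approximation of the quadratic term}\label{sec-ren}

In this section we work under $\tP$. We use only that $R\to\infty$, $b/\log n\to\infty$ and $bR^{-K}\to0$. For a sequence $U=U_n$ of random variables, define the seminorm
\[
[U]=\lim_{\delta\downarrow0}\ \limsup_{n\to\infty}\ \max_{2\le q\le\delta b}\frac{\|U\|_{L^q}}q ,
\]
where $q$ is an integer. If $[U]<\eps$, Markov's inequality gives, for some $\delta>0$ and $n$ large,
\begin{equation}\label{markov}
\tP(|U|>t)\le(2\eps/t)^2\ \text{ for all }t>0,\qquad\tP(|U|>t)\le e^{2-t/(e\eps)}\ \text{ for }t\le\delta b .
\end{equation}
Put
\[
\Psi_d(\phi)=\sum_{j=0}^d\phi_j^2-\frac1\mu\Big(1+\frac N{4\pi}+\sum_{j=1}^d\kappa_j\Big).
\]
Since $\sum\kappa_j^2<\infty$, $\Psi_d(\phi^\infty)$ converges in $L^2$. We call its limit $W^\infty$.

\begin{lemma}\label{ren}
We have $[W+\zeta-\Psi_d(\phi)]\to0$ as $d\to\infty$.
\end{lemma}

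\begin{proof}
We use the quantities $\sigma_R(h)$ and $F(h)$ of Lemma \ref{tilted}, and its bound
\begin{equation}\label{bern}
\|\ip{h,\phi}\|_{L^q}\le C\big(\sigma_R(h)\sqrt q+F(h)\,q/\sqrt b\big).
\end{equation}
With \eqref{EL}, it gives $[\zeta]=0$ and $[\phi_0^2-\ip{e_0,\phi}^2]=0$. So we may drop $\zeta$, and replace $\phi_0$ by $\ip{e_0,\phi}$.

\medskip\noindent{\bf Step 1.} We first study $Y_M=\ip{\phi,g_M\phi}$. With $\hat\phi(p)=\ip{e^{ip\cdot z},\phi}$,
\[
Y_M=(2\pi)^{-3}\int_{[-\pi R,\pi R]^3}|\hat\phi(p)|^2\,\hat g_M(p)\,dp,\qquad\hat g_M(p)\le\frac C{M^2+|p|^2}.
\]
A summation by parts gives $F(e^{ip\cdot z})\le C/(1+|p|)$. Also, $e^{ip\cdot z}-e^{ip'\cdot z}$ has norm at most $C|p-p'|$ in $L^2(\omega)$. By \eqref{bern}, for $q\le b$,
\[
\|\hat\phi(p)\|_{L^q}\le\frac{C\sqrt q}{1+|p|},\qquad\|\hat\phi(p)-\hat\phi(p')\|_{L^q}\le C\Big(|p-p'|\sqrt q+\frac q{\sqrt b}\Big).
\]
Minkowski's inequality yields
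\begin{equation}\label{Y}
[Y_M]\le C/M .
\end{equation}
In the same way, the part $|p|>r$ of the integral has seminorm at most $C/r$, and $[|\hat\phi(p)|^2-|\hat\phi(p')|^2]\le C|p-p'|$. Hence $Y_M$ is approximated in $[\,\cdot\,]$ by finite Riemann sums whose points and weights do not depend on $n$. The same sums, computed on $\phi^\infty$, approximate in $L^2$ the corresponding integral $Y^\infty_M$ over $\R^3$.

\medskip\noindent{\bf Step 2.} We now express $W$ in terms of $Y_M$. For the tilted chain, $\mathcal L=\Delta_R+B$, where
\[
B=\sum_e\beta_e\nabla_e,\qquad\beta_e=R\Big(\frac{f(\cdot+e/R)}{\sP f}-1\Big).
\]
The $\beta_e$ are uniformly bounded and Lipschitz, $\sum_e\beta_e=0$, and $\beta_e+\beta_{-e}=O(1/R)$.

Write \eqref{tanaka} with $\varpi=\omega$ for the path $(X_0,\dots,X_n)$, and again for $(X_{n-1},\dots,X_0,X_{-1})$, which has the same law. Call $\M'$ the second martingale. When we add the two formulas, the terms $\mathcal Lg(\delta_{X_i}-\omega)(X_j)$ appear once for each pair $(i,j)$, and once more for $i=j$. As $\ip{\omega,\mathcal Lu}=0$ for all $u$, the sum over all pairs is $n^2\ip{\phi,\mathcal Lg\phi}/b$. Each diagonal term is $-R^3+O_M(R)$, because $\nabla_eg(0)$ does not depend on $e$ and $\sum\beta_e=0$. We multiply by $6/n$, and use \eqref{green3} and $\|g\omega\|_\infty\le CM^{-2}$. This gives
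\begin{equation}\label{twosided}
\begin{split}
W={}&M^2Y_M-\frac{3M}\pi+\ip{\phi,Bg\phi}+6(\M+\M')\\
&-\frac6{\sqrt b}\big(g\phi(X_n)+g\phi(X_{-1})\big)+O(M^{-2})+o(1),
\end{split}
\end{equation}
with deterministic bounds on the last two terms.

We claim that
\begin{equation}\label{comm}
|\ip{\phi,Bg\phi}|\le CY_M .
\end{equation}
Put $u=g\phi$, so that $\phi=(M^2-\Delta_R)u$ and $Y_M=M^2\|u\|^2+\|\nabla u\|^2$. Grouping $e$ with $-e$, we write $B$ as a sum of terms of two kinds.
\begin{itemize}
\item A second difference $\nabla_e\nabla_{-e}$ times a function which is $O(R^{-2})$. It contributes at most $CR^{-2}\|(M^2-\Delta_R)u\|^2\le CY_M$.
\item A term $\beta\partial$, where $\beta$ is bounded and Lipschitz and $\partial=(\nabla_e-\nabla_{-e})/2$. Since $\partial$ is antisymmetric, $|\ip{w,\beta\partial w}|=\frac12|\ip{w,(\beta\partial-\partial\beta)w}|\le C\|w\|^2$. Apply this to $w=Mu$ and, after a summation by parts, to $w=\nabla_{e'}u$. The terms in which $\nabla_{e'}$ falls on $\beta$ are at most $C\|\nabla u\|^2$.
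\end{itemize}
This proves \eqref{comm}.

\medskip\noindent{\bf Step 3.} We bound the martingales. For $\varkappa=g$ or $\varkappa=\nabla_eg$, and $j\le n$, let
\[
U_j=\frac1{\sqrt b\,R^2}\sum_{i=0}^j\big(\varkappa(X_0-X_i)-\varkappa\omega(X_0)\big).
\]
We claim that
\begin{equation}\label{U}
\|U_j\|_{L^q}\le C\sqrt{q/M}+C_M\big(\sqrt{q\log n}+q\big)/\sqrt b .
\end{equation}
Let $T$ be an even integer with $|T-R^2|\le1$.

Consider first the terms with $i\ge T$, and condition on $X_0=x$. For $h=\varkappa(x-\cdot)$, Hardy's inequality gives $F(h)\le C$, and a summation by parts gives $\sigma_R(h)\le C\|g\|\le CM^{-1/2}$. By Lemma \ref{tilted}(ii) and (iii), this part of $U_j$ has conditional Laplace transform at most $Cf(x)^{-1}e^{C\theta^2/M}$, for $|\theta|\le c\sqrt b$. Since $\ip{1/f,\omega}\le C$, it satisfies \eqref{U}.

For the terms with $i<T$, the centering contributes $O(b^{-1/2})$. Over $T$ steps, the tilted law has density at most $Ce^{C|X_T-X_0|}$ with respect to that of the simple walk from the same point, and this is bounded in $L^2$. By Cauchy--Schwarz, it is enough to consider the simple walk. Write $\varkappa=M^2h-\Delta_Rh$ with $h=g*\varkappa$. By \eqref{green2} and Dynkin's formula, the sum $R^{-2}\sum\varkappa(X_0-X_i)$ is $O_M(1)$ plus a martingale. The squared increments of the latter are at most $CR^{-2}|X_i-X_0|_R^{-2}$. By Hardy's inequality and Lemma \ref{FK}, the sum $S$ of these bounds satisfies $Ee^{cS}\le n^C$. So, by Jensen's inequality, the martingale has Laplace transform at most $(Ee^{2\theta^2S})^{1/2}\le n^{C\theta^2}$ for $|\theta|\le c$. This proves \eqref{U}.

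By time reversal, $\sqrt b\,\nabla_eu_j(X_j)/n$ has the law of $U_j$. For martingale increments $D_j$ and $q\ge2$, one has $\|\sum D_j\|_{L^q}^2\le(q-1)\sum\|D_j\|_{L^q}^2$ (see \cite{Rio}). Hence $\|\M\|_{L^q}\le C\sqrt q\max_{j,e}\|U_j\|_{L^q}$. As $b\gg\log n$, we get $[\M]=[\M']\le CM^{-1/2}$. Likewise, \eqref{U} with $\varkappa=g$ shows that the boundary term in \eqref{twosided} has seminorm $0$. With \eqref{Y} and \eqref{comm}, we obtain
\begin{equation}\label{WY}
\big[W-M^2Y_M+3M/\pi\big]\le CM^{-1/2}.
\end{equation}

\medskip\noindent{\bf Step 4.} We show that $M^2Y_M^\infty-3M/\pi\to W^\infty$ in $L^2$. Let $\mathcal C$ be the covariance operator of $\phi^\infty$ on $L^2(\R^3)$, and let $J_M=M^2(M^2-\Delta)^{-1}$. By \eqref{field}, $\mu\mathcal C-\K$ is of trace class. So $\mathcal C$ is Hilbert--Schmidt, and as $J_M\to1$ strongly, the centered variables converge in $L^2$. For the means,
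\[
\mu E[M^2Y_M^\infty]=\operatorname{tr}(J_M^{1/2}\K J_M^{1/2})+\operatorname{tr}(\mu\mathcal C-\K)+o(1),
\]
and the first trace is
\[
M^2\int(Q*Q)(z)\frac{e^{-(M+1)|z|}}{(4\pi|z|)^2}\,dz=\frac{N(M-1)}{4\pi}+o(1)=\frac{3\mu M}\pi-\frac N{4\pi}+o(1).
\]
This is as required, since $\mu EW^\infty=\operatorname{tr}(\mu\mathcal C-\K)-N/(4\pi)$.

\medskip\noindent{\bf Step 5.} Let $\Psi(\phi)$ be a constant plus a quadratic form in $y=(\ip{h_i,\phi})_{i\le r}$, where the $h_i$ are fixed, bounded and continuous. We claim that
\begin{equation}\label{poly}
[\Psi(\phi)]\le C\|\Psi(\phi^\infty)\|_{L^2},
\end{equation}
with $C$ absolute. We may assume that the $\ip{h_i,\phi^\infty}$ are orthonormal, since only constant functions have zero variance and $\ip{1,\phi}=0$. Then the constant term and the operator norm of the form are at most $C\|\Psi(\phi^\infty)\|_{L^2}$, up to a factor $\sqrt r$ for the former. By \eqref{bern} and a net of the sphere with $5^r$ points, $\||y|^2\|_{L^q}\le Cq$ for $r\le q\le\delta b$, if $\delta$ is small. This settles the orders $q\ge r$. For $q<r$, the central limit theorem of Lemma \ref{local} and \eqref{bern} give $\|\Psi(\phi)\|_{L^q}\to\|\Psi(\phi^\infty)\|_{L^q}$. By Gaussian hypercontractivity the limit is at most $q\|\Psi(\phi^\infty)\|_{L^2}$.

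Finally, apply \eqref{poly} to the Riemann sums of Step 1 minus $\Psi_d$. With \eqref{WY},
\[
[W-\Psi_d(\phi)]\le CM^{-1/2}+C\|M^2Y_M^\infty-3M/\pi-\Psi_d(\phi^\infty)\|_{L^2}.
\]
We let $M\to\infty$, and then $d\to\infty$.
\end{proof}

\subsection{Proof of \eqref{main2}}\label{sec-lap}

\noindent{\bf Step 1.} We first fix the center. Let $\chi$ be a continuous probability density supported in the unit ball of $\R^3$, and put
\[
\Phi(a)=\big(\ip{e_i(\cdot-a),\rho}\big)_{i=1,2,3},\qquad\Omega_\delta=(\gamma b)^{3/2}\int_{\R^3}\chi\big(\sqrt b\,\Phi(a)\big)\,1_{\G_a(\delta)}\,da .
\]
Let $\delta$ be small and $n$ large. If $\G_{a_0}(\delta)$ holds, then $\G_a(\delta)$ can hold only for $|a-a_0|\le C\delta$, and on this ball $D\Phi=\sqrt\gamma\,\mathrm{Id}+O(\delta)$. A change of variables shows that $\Omega_\delta\le1+C\delta$ always.

If $\G_{a_0}(\delta')$ holds with $\delta'$ much smaller than $\delta$, then $|\Phi(a_0)|\le C\delta'$, and $\G_a(\delta)$ holds for all $|a-a_0|\le c\delta$. The image of this ball by $\Phi$ contains $B(0,b^{-1/2})$, so that $\Omega_\delta\ge1-C\delta$. By Lemma \ref{loc},
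\begin{equation}\label{gauge}
P_0(\A)=(1+O(\delta))\,E_0[1_\A\Omega_\delta]+O(e^{-(1/2+\eta)b}),\qquad\eta=\eta(\delta)>0 .
\end{equation}

\medskip\noindent{\bf Step 2.} We translate the path by $-a$. The integral over $a$ becomes an average over the translates $\LL$, together with $R^{-3}$ times a sum over the starting point in $\LL$. Given the starting point, the law of the simple walk has density $e^{b\ip{v,\rho}}f(X_0)/f(X_n)$ with respect to the tilted law. Moreover $b\ip{v,\rho}=b\ip{v,\omega}-\mu_RL$, and $\omega=(1+o(1))f^2$ uniformly. Since $\omega$ is even, $\sqrt b\,\Phi(0)=(\phi_1,\phi_2,\phi_3)+o(1)$. Hence
\begin{equation}\label{change}
E_0[1_\A\Omega_\delta]\sim\gamma^{3/2}\,b\,e^{b\ip{v,\omega}}\times(\text{average over $\LL$ of }H_n),
\end{equation}
where
\[
H_n=\sqrt b\;\tE\Big[\frac{\chi\big((\phi_1,\phi_2,\phi_3)+o(1)\big)\,e^{-\mu_RL}}{f(X_0)f(X_n)}\ ;\ L+W+\zeta\ge o(1),\ \G_0(\delta)\Big].
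\]
In view of \eqref{series}, \eqref{gauge} and \eqref{change}, it suffices to prove that $\gamma^{3/2}H_n\to A$ for each small $\delta$, along any sequence of translates.

\medskip\noindent{\bf Step 3.} For an interval $J$ of length one, define the measure
\[
\nu_J(\mathcal B)=\sqrt b\;\tE\Big[\frac1{f(X_0)f(X_n)}\ ;\ \mathcal B,\ L\in J,\ |X_0|\vee|X_n|\le\delta b\Big].
\]
By Lemma \ref{window}, its mass is bounded. Let $\RR_d=W+\zeta-\Psi_d(\phi)$. We claim that there are $\eps_d\to0$ and $\delta_d>0$ such that, for $\delta\le c$ and $n$ large,
\begin{align}
\nu_J(|\RR_d|>t)&\le C(\eps_d/t)^{2/3}+e^{-cb}&&\text{for all }t>0,\label{R1}\\
\nu_J(|\RR_d|>t)&\le Ce^{-t/\eps_d}+e^{-cb}&&\text{for }t\le\delta_db.\label{R2}
\end{align}
For a time interval $I$, put $\phi_I=\frac{\sqrt b}n\sum_{i\in I}(\delta_{X_i}-\omega)$. Define $\RR_d(I)$ by replacing $\phi$ by $\phi_I$ in $\RR_d$, and multiplying the constant terms by $|I|/n$. If $|I|\ge n/4$, Lemma \ref{ren} with time horizon $|I|$ and the same $R$ shows that $[\RR_d(I)]\to0$ as $d\to\infty$. Cut $[0,n)$ into thirds $I_1,I_2,I_3$. Then
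\[
\RR_d=\RR_d(I_1\cup I_2)+\RR_d(I_2\cup I_3)-\RR_d(I_2)+\RR',
\]
where $\RR'$ is bilinear in $(\phi_{I_1},\phi_{I_3})$. By this very identity, $[\RR']\to0$ as well. Each of the four terms ignores one of the thirds. So \eqref{R1} and \eqref{R2} follow from \eqref{markov} and Lemma \ref{window}(a).

\medskip\noindent{\bf Step 4.} We show that large values of $|L|$ do not contribute. Let $\mu'=\mu(1-\kappa_4)/(2\kappa_4)$. Since $\kappa_4<1/3$, we have $\mu'>\mu$, and we fix $\mu''\in(\mu,\mu')$. We claim that for each $d$ there are $C,c$ such that, for $\delta\le c$ and $t\le cb$,
\begin{equation}\label{finite}
\nu_J\Big(\sum_{i=4}^d\phi_i^2>t\Big)\le Ce^{-\mu''t}+e^{-cb}.
\end{equation}
Let $\eta>0$ be small. Using a finite net, it is enough to bound $\nu_J(\ip{h,\phi}>(1-\eta)\sqrt t)$, for $h$ a unit vector in the span of $e_4,\dots,e_d$. By \eqref{field}, $\lim\sigma_R^2(h)\le1/(2\mu')$. So Lemma \ref{tilted}(ii) gives, for $|I|\ge\eps n$ and $0\le x\le c(d,\eta,\eps)\sqrt b$,
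\[
\tP(\ip{h,\phi_I}>x)\le C\exp\big(-(1-\eta)\mu'x^2n/|I|\big).
\]
Cut time at $\eps n$ and $(1-\eps)n$. Either the middle interval contributes at least $(1-3\eta)\sqrt t$ to $\ip{h,\phi}$, or one of the two others contributes at least $\eta\sqrt t$. We use Lemma \ref{window}(b) in the first case, and Lemma \ref{window}(a) in the second. Choosing $\eta$, and then $\eps$, small enough, we get \eqref{finite}.

Now let $J_j=[-j-1,-j)$. On $\G_0(\delta)$ we have $|L|\le C\delta b$, so only $|j|\le C\delta b$ occurs in $H_n$. The windows with $j<-j_0$ contribute at most $Ce^{-\mu j_0/2}$. For $j>j_0$, wherever $L\in J_j$ and the integrand of $H_n$ does not vanish,
\[
W+\zeta\ge j-1,\qquad\phi_1^2+\phi_2^2+\phi_3^2\le2,\qquad\phi_0^2=\frac{L^2}{4bs}\le C\delta j .
\]
Choose $\eta$ with $(1-2\eta)\mu''>\mu$. Then choose $d$ with $\eta/\eps_d>\mu''$, and then $\delta$ small and $j_0$ large. Either $|\RR_d|>\eta j$, or $\sum_{i=4}^d\phi_i^2>(1-2\eta)j$. By \eqref{R2} and \eqref{finite}, these windows contribute at most
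\[
C\sum_{j_0<j\le C\delta b}e^{\mu_Rj}\big(e^{-(1-2\eta)\mu''j}+e^{-cb}\big)\le Ce^{-cj_0}+o(1).
\]
Here we used that $\mu_R\to\mu$, and that $c$ does not depend on $\delta$.

\medskip\noindent{\bf Step 5.} It remains to treat $\{|L|\le j_0\}$, where $e^{-\mu_RL}$ is bounded. We make three modifications.
\begin{itemize}
\item By Lemma \ref{window}(a), we may restrict to $|X_0|\vee|X_n|\le r$, with an error which vanishes as $r\to\infty$.
\item We may then drop $\G_0(\delta)$. Indeed $\|g_1\phi\|^2\le Y_1$, so by \eqref{Y} its first condition fails with probability $O(b^{-2})$.
\item By \eqref{R1}, we may replace $W+\zeta$ by $\Psi_d(\phi)\pm\eta$, with an error which vanishes as $d\to\infty$, for any $\eta>0$.
\end{itemize}
We can now apply the local limit theorem \eqref{LLT}. Conditioning on $\phi_0^\infty=0$ amounts to subtracting from $(\phi_j^\infty)_j$ a square summable sequence times $\phi_0^\infty$. So $\Psi_d(\phi^\infty)$ converges in probability under the conditional law too, and we still call the limit $W^\infty$. Let $r,d\to\infty$, then $\eta\to0$, and then $j_0\to\infty$. As $\int_{-W}^\infty e^{-\mu\ell}d\ell=e^{\mu W}/\mu$, we obtain
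\begin{equation}\label{limH}
\lim_{n\to\infty}H_n=\frac{\|f_0\|_1^2}{2\mu\sqrt s}\ \mathfrak p\ E\big[\chi(\phi_1^\infty,\phi_2^\infty,\phi_3^\infty)\,e^{\mu W^\infty}\,\big|\,\phi_0^\infty=0\big],
\end{equation}
where $\mathfrak p$ is the density of $\phi_0^\infty$ at $0$.

\medskip\noindent{\bf Step 6.} We compute this Gaussian integral. On $\{\phi_0^\infty=0\}$,
\[
\mu W^\infty=\sum_{j\ge1}\big(\mu(\phi_j^\infty)^2-\kappa_j\big)-1-\frac N{4\pi}.
\]
The variables $\phi^\infty_1,\phi^\infty_2,\phi^\infty_3$ are independent of the others and have variance $1/(2\mu)$. They give the factor $e^{-1}(\mu/\pi)^{3/2}$.

Without conditioning, the exponential of the sum over $j\ge4$ has mean $D$. Taken as a weight, it changes the variance of $\phi_j^\infty$ into $\kappa_j/(\mu(1-3\kappa_j))$, and so that of $\phi_0^\infty$ into
\[
\frac s\mu\sum_{j\ge4}\frac{\kappa_j}{1-3\kappa_j}\Big(\int e_j\Big)^2=\frac s\mu\Big(\ip{Q,L_+^{-1}Q}+\frac1{2s}\Big).
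\]
For this equality, expand $(1-\Delta)^{-1/2}Q$ in the orthonormal basis $\kappa_j^{-1/2}(1-\Delta)^{-1/2}Qe_j$, and note that the term $j=0$ of the sum would be $-1/(2s)$. Since $L_+(Q+z\cdot\nabla Q)=-2Q$, we have $\ip{Q,L_+^{-1}Q}=N/4$. The new variance is thus $3/(2\mu)$, and the new density at $0$ is $\sqrt{\mu/(3\pi)}$. Altogether,
\[
\gamma^{3/2}\lim H_n=\gamma^{3/2}\,\frac{\|f_0\|_1^2}{2\mu\sqrt s}\Big(\frac\mu\pi\Big)^{3/2}\sqrt{\frac\mu{3\pi}}\ e^{-2-N/(4\pi)}D .
\]
As $\gamma=\|\nabla(Q^2)\|_2^2/(3N^2)$, this is the constant $A$ of \eqref{constA}. This proves \eqref{main2}, and \eqref{main1} is the case $k=0$, $\xi=(y-m)n$. \qed

\section{Application to the level sets: proof of Proposition \ref{levels}}\label{sec-levels}

Here $\xi=(y-m)n$, so that $nR^{-3}\omega\to u$ and $R^3/n\to4/(N(y-m))$.

\medskip\noindent{\bf Step 1.} We first work under $\tP$, on a time interval of length $\tau n$. Let $l(x)$ be the number of visits to $x\in\LL$. Take sites $x\to z$ and $x'\to z'$, with either $x=x'$ or $z\ne z'$. The transition probabilities satisfy, vaguely on $[0,\infty)$,
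\[
\sum_{j\ge1}\tilde p_j(x,x')\,\mathrm{Dirac}_{j/n}\longrightarrow(G-1)1_{\{x=x'\}}\,\mathrm{Dirac}_0+u(z')\,dt .
\]
Indeed, for fixed $j$ they are asymptotically those of the simple walk, for $j\le2T$ they are at most $Cj^{-3/2}$, and for $j\ge2T$ they are given by \eqref{mix}.

The joint binomial moments of $(l(x),l(x'))$ are sums, over ordered times, of products of these probabilities. For $z\ne z'$ they therefore converge to those of independent copies of $\ell(\tau u(z))$ and $\ell(\tau u(z'))$. These variables have exponential moments, so convergence in law holds. By Chebyshev's inequality,
\[
R^{-3}\big|\{x:|x|\le r,\ l(x)=j\}\big|\longrightarrow\int_{|z|\le r}P\big(\ell(\tau u(z))=j\big)\,dz
\]
in probability. We may take $r=\infty$, since the mean number of visited sites with $|x|>r$ is at most $Cne^{-r}$.

\medskip\noindent{\bf Step 2.} Let $\mathcal B$ be the event that $|\{x:l_n(x)=j\}|/n$ differs from $\alpha_j$ by more than $\eta$. Removing the first and the last $\eps n$ steps changes this ratio by at most $2\eps$. By Step 1, if $\eps$ is small, $\mathcal B$ is contained in an event which depends on the remaining steps and whose $\tP$-probability tends to $0$. Lemma \ref{window}(b) gives $\sup_J\nu_J(\mathcal B)\to0$, for $\delta$ small.

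As $\mathcal B$ is invariant under translations, we can insert it in Steps 1 and 2 of Section \ref{sec-lap}. By Step 4 there, only finitely many windows $J_j$ matter. Hence $P_0(\mathcal B\,|\,\A)\to0$.

Finally, $E[\ell(u)^2]=u^2+mu$ gives $\sum j^2\alpha_j=y$. By \eqref{main1}, $\Sigma_n^2/n\to y$ in conditional probability. The statement on $K_n$ follows by subtracting finitely many level sets. The statement on the range follows since at most $n/j$ sites are visited more than $j$ times, and $1-e^{-t}<t$ for $t>0$. \qed

\section{Appendix}

We construct here the function $f$, and prove the estimates on additive functionals used above.

\subsection{An approximate ground state}

\begin{lemma}\label{ground}
Fix $K\ge2$. For $R$ large there is a smooth even function $f$ on $\R^3$, continuous in $R$, such that $f/f_0-1$ and each of its derivatives are $O(1/R)$ uniformly, and \eqref{EL} holds. Moreover, $\int\omega^2$ and $\int v\omega$ have expansions in powers of $R^{-2}$ up to $O(R^{-K})$. Their coefficients do not depend on $K$, and the first ones are $s$ and $-1/2$.
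\end{lemma}

\begin{proof}
Let $\mathcal S$ be the space of smooth even functions all of whose derivatives are $O(e^{-(1-\eta)|z|})$ for every $\eta>0$. The operator $L_+$ is invertible on even $L^2$ functions. Writing $L_+w=h$ as $w=(1-\Delta)^{-1}(3Q^2w+h)$, we see that $L_+^{-1}$ preserves $\mathcal S$.

Insert a series $\sum_jR^{-2j}f_j$ in the equation
\[
\sP f=f\exp\big(R^{-2}(\tfrac16-2\mu f\sP f)\big).
\]
The order $R^{-2}$ is the equation of $f_0$. For $j\ge1$, the order $R^{-2j-2}$ says that $L_+f_j$ is a polynomial without constant term in $f_0,\dots,f_{j-1}$ and their derivatives of even order. This defines $f_j\in\mathcal S$. For the series stopped at $j=K$, Taylor's formula shows that the two sides differ by $O(R^{-2K-4}e^{-(1-\eta)|z|})$.

Let $r=K\log R$. Let $\vartheta$ be smooth and radial, equal to 1 on $B(0,1)$ and supported in $B(0,2)$. Put
\[
f=f_0+\vartheta(\cdot/r)\sum_{j=1}^KR^{-2j}f_j .
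\]
On $B(0,2r)$, $f_j/f_0$ and its derivatives are $O(R^\eps)$ for every $\eps>0$. This gives the bounds on $f/f_0$, and $\|h_R\|_\infty=O(1/R)$. On $B(0,r-1)$ we have $h_R=O(R^{-K})$, and the rest of the space has $\omega$-measure $O(R^{-2K})$. So \eqref{EL} holds. The cutoff changes $Z$ and $\int\omega^2$ by $O(R^{-K})$, and the expansions follow.
\end{proof}

\begin{remark}
To find $c_1$, note that
\[
v=\frac{\Delta f}{6f}+\frac1{72R^2}\Big(\sum_i\frac{\partial_i^4f_0}{f_0}-\Big(\frac{\Delta f_0}{f_0}\Big)^2\Big)+o(R^{-2}).
\]
Since $\int(f_0\Delta f_1-f_1\Delta f_0)=0$, we have $-\ip{\Delta f/(6f),\omega}=\frac12+\mu(\|\omega\|^2-s)+o(R^{-2})$, and this is $\lambda/(2b)+o(R^{-2})$. So $72c_1=\|\Delta f_0\|_2^2-\sum_i\|\partial_i^2f_0\|_2^2$, which equals $\frac25\|\Delta f_0\|_2^2$ as $f_0$ is radial.
\end{remark}

\subsection{Exponential moments}

Let $\mathsf Q$ be a reversible Markov operator, and let $\Lambda$ be the top of the spectrum of $V-R^2(1-\mathsf Q)$. As quadratic forms, $\mathsf Q\le1+(\Lambda-V)/R^2\le e^{(\Lambda-V)/R^2}$. Since $\mathsf Q$ preserves positivity, this gives
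\begin{equation}\label{opnorm}
\big\|e^{V/(2R^2)}\,\mathsf Q\,e^{V/(2R^2)}\big\|\le e^{\Lambda/R^2}.
\end{equation}
The walk can reach at most $(2n+1)^3$ sites in $n$ steps. So \eqref{opnorm} with $\mathsf Q=\sP$ yields the following lemma.

\begin{lemma}\label{FK}
If $\|V\|_\infty\le R^2$ and $j\le n$, then for the simple walk from any point,
\[
E\exp\Big(R^{-2}\sum_{i<j}V(X_i)\Big)\le Cn^{3/2}e^{b\Lambda_R(V)^+}.
\]
\end{lemma}

We turn to the tilted chain. We write $\ip{\cdot,\cdot}_\omega$ and $\|\cdot\|_\omega$ for the product and the norm of $L^2(\omega)$. Put $\bar h=h-\ip{h,\omega}$, $\EE(u)=R^2\ip{u,(1-\tilde\sP)u}_\omega$, and
\[
\sigma_R^2(h)=2\sup_u\big(2\ip{\bar h,u}_\omega-\EE(u)\big),\qquad F(h)=\sup\big\{|\ip{h,u^2}_\omega|:\ \|fu\|_{H^1}\le1\big\}.
\]
Let $\psi_{x,j}$ be the density with respect to $\omega$ of $X_j$ given $X_0=x$. Recall that $T$ is even and $|T-R^2|\le1$.

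\begin{lemma}\label{tilted}
The following holds for $R$ large.

(i) If $\ip{u,\omega}=0$, then $\|fu\|_{H^1}^2\le C\EE(u)$. Hence $\sigma_R(h)\le C\|h\|_\omega$ and $\sigma_R(h)\le CF(h)\le C\|h\|_\infty$. If $h$ converges uniformly to a bounded continuous $h_\infty$, then $\sigma_R^2(h)\to E\ip{h_\infty,\phi^\infty}^2$.

(ii) If $F(h)\le c$ and $X_0$ has density $\psi$ with respect to $\omega$, then
\[
\tE\exp\Big(R^{-2}\sum_{i<j}\bar h(X_i)\Big)\le C\|\psi\|_\omega\exp\Big(\frac j{2R^2}\big(1+CF(h)\big)\sigma_R^2(h)\Big).
\]
In particular \eqref{bern} holds for every bounded $h$.

(iii) We have $\|\psi_{x,T}\|_\omega\le C/f(x)$. For $j\ge2T$ and $x'$ of the right parity,
\begin{equation}\label{mix}
|\psi_{x,j}(x')-2|\le\frac{Ce^{-cj/R^2}}{f(x)f(x')}.
\end{equation}
\end{lemma}

\begin{proof}
(i) With $w=fu$,
\[
Z\,\EE(u)=\tfrac16\|\nabla w\|^2+\ip{R^2(\sP f/f-1),w^2}=\tfrac16\big(\|w\|_{H^1}^2-\ip{Q^2+o(1),w^2}\big).
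\]
Suppose that $\|w\|_{H^1}=1$, $\ip{u,\omega}=0$ and $\EE(u)\to0$ along a sequence $R\to\infty$. The multilinear interpolations have a weak limit point $w_\infty$ in $H^1(\R^3)$, orthogonal to $Q$. By Rellich's theorem, $\int Q^2w_\infty^2=1\ge\|w_\infty\|_{H^1}^2$. This is impossible, as $1-\Delta-Q^2$ is nonnegative with kernel $\R Q$. The bound $\sigma_R\le CF$ follows from $4u=(u+1)^2-(u-1)^2$.

The same compactness argument for the upper bound, and smooth test functions for the lower bound, show that
\[
\sigma_R^2(h)\to2\sup_w\big(2\ip{f_0\bar h_\infty,w}-\tfrac16\ip{w,(1-\Delta-Q^2)w}\big).
\]
Expanding $(1-\Delta)^{1/2}w$ in the basis $\kappa_j^{-1/2}(1-\Delta)^{-1/2}Qe_j$ gives the variance prescribed by \eqref{field}.

(ii) Write a unit vector of $L^2(\omega)$ as $\alpha+u$, with $\alpha$ constant and $\ip{u,\omega}=0$. By (i),
\[
\ip{\bar h,(\alpha+u)^2}_\omega-\EE(u)\le2|\ip{\bar h,u}_\omega|-(1-CF(h))\EE(u)\le\frac{\sigma_R^2(h)}{2(1-CF(h))}.
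\]
Testing $F$ on a single site gives $\|h\|_\infty\le CR^2F(h)$. The exponential bound now follows from \eqref{opnorm}. Applied to multiples of $h$, it gives Bernstein tails, and so \eqref{bern}.

(iii) For $j\le2T$, the transition probabilities are at most $Cf(x')/f(x)$ times those of the simple walk. This gives the first bound. By (i), $\tilde\sP$ has a spectral gap at least $c/R^2$, and its spectrum is symmetric since the lattice is bipartite. So \eqref{mix} follows from $\psi_{x,j}(x')=\ip{\psi_{x,T},\tilde\sP^{j-2T}\psi_{x',T}}_\omega$.
\end{proof}

\subsection{Local limit estimates}

Let $h=(h_1,\dots,h_r)$ converge uniformly, as $R\to\infty$, to a vector $h_\infty$ of bounded continuous functions. On $L^2(\omega)$, restricted to either parity class, define
\[
\sT_\theta u(x)=\tE\big[e^{i\theta\cdot H}u(X_T)\,\big|\,X_0=x\big],\qquad H=R^{-2}\sum_{i<T}\bar h(X_i).
\]

\begin{lemma}\label{local}
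Under $\tP$, the triple $(\ip{h,\phi},X_0,X_n)$ converges in law to $\ip{h_\infty,\phi^\infty}$ together with two independent points of density $\omega_0$, independent of $\phi^\infty$. If the components of $h_\infty$ are linearly independent modulo constants, then for every $\theta_0$ there is $c>0$ such that, for $R$ large,
\begin{equation}\label{contr}
\|\sT_\theta\|\le1-c|\theta|^2\quad\text{for }|\theta|\le\theta_0 .
\end{equation}
Finally, if $\Xi$ is bounded and continuous, with compact support in its first variable, then
\begin{equation}\label{LLT}
\begin{split}
&\sqrt b\,\tE\,\Xi\big(L,(\phi_j)_{j\le d},X_0,X_n\big)\\
&\qquad\to\frac{\mathfrak p}{2\sqrt s}\int E\big[\Xi(\ell,(\phi_j^\infty)_{j\le d},z,z')\,\big|\,\phi_0^\infty=0\big]\omega_0(z)\omega_0(z')\,d\ell\,dz\,dz' .
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
We follow Nagaev's method \cite{Nagaev}. As $H$ is bounded, $\theta\mapsto\sT_\theta$ is analytic, with bounds uniform in $R$. The operator $\sT_0$ has the simple eigenvalue 1, with a uniform gap. For small $\theta$, $\sT_\theta$ thus has a leading eigenvalue
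\[
\exp\big(-\tfrac12\sigma_R^2(\theta\cdot h)+O(R^{-2}|\theta|^2+|\theta|^3)\big).
\]
Its eigenprojection is within $O(|\theta|)$ of the projection on constants, and the powers of the remaining part decay geometrically, uniformly in $R$. The first assertion follows by taking $\theta$ of order $b^{-1/2}$.

For \eqref{contr}, let $x,x'\in B(0,1)$ have the same parity. Let $H,H'$ be independent copies of $H$ under the bridge from $x$ to $x'$. Then
\[
1-|Ee^{i\theta\cdot H}|^2=E[1-\cos(\theta\cdot(H-H'))]\ge c|\theta|^2 .
\]
To see the inequality, note that the tilted bridge has a density bounded below with respect to the simple walk bridge, and that the latter converges to a Brownian bridge. For a unit vector $\hat\theta$, the limit of $\hat\theta\cdot H$ is a continuous non-constant functional of the Brownian bridge. The support of its law is therefore a non-trivial interval. Compactness in $(x,x',\theta,\theta/|\theta|)$ gives the bound.

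For such $x,x'$ we also have $\tilde p_T(x,x')\ge cR^{-3}$. So for unit vectors $u,w$,
\[
|\ip{w,\sT_\theta u}_\omega|\le\ip{|w|,\sT_0|u|}_\omega-c|\theta|^2\ip{|w|,1_{B(0,1)}}_\omega\ip{|u|,1_{B(0,1)}}_\omega .
\]
If $|u|$ and $|w|$ are both close to constants, the last product is bounded below. Otherwise the first term is at most $1-c$, by the gap. This proves \eqref{contr}.

For \eqref{LLT}, let $\psi$ be integrable with a compactly supported Fourier transform. By Fourier inversion,
\[
\sqrt b\,\psi(L)=\frac1{2\pi}\int\hat\psi(t/\sqrt b)\,e^{2it\sqrt s\,\phi_0}\,dt .
\]
Multiply by a complex exponential of $((\phi_j)_{j\le d},X_0,X_n)$, and take expectations. By \eqref{contr} with $h_\infty=(e_0,\dots,e_d)$, the integrand is bounded by $Ce^{-ct^2}$. By the first assertion it converges. This gives \eqref{LLT} for such products. Take $\psi(\ell)=\psi_0(\ell)e^{i\theta\ell}$ with a fixed $\psi_0>0$, and conclude by L\'evy's continuity theorem.
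\end{proof}

\begin{lemma}\label{window}
For $0<\eps\le1/4$ there are $C,c>0$ such that, for $\delta\le c$, $n$ large, and every interval $J$ of length one:

(a) $\nu_J(\mathcal B)\le C\tP(\mathcal B)^{1/3}+e^{-cb}$, if $\mathcal B$ does not depend on the positions in the interior of some time interval $I\subset[0,n]$ of length at least $\eps n$;

(b) $\nu_J(\mathcal B)\le C\tP(\mathcal B)+e^{-cb}$, if $\mathcal B$ depends only on the positions at times in $[\eps n,(1-\eps)n]$.
\end{lemma}

\begin{proof}
By \eqref{mix}, there is $c'=c'(\eps)>0$ such that $1\le\psi_{x,j}(x')\le3$ whenever $j\ge\eps n/2$, $|x|\vee|x'|\le c'b$, and the parities match. As $\|\psi_{x,j}\|_\omega^2=\psi_{x,2j}(x)$, this norm is also bounded for $j\ge\eps n/4$.

Condition on the positions $x,x'$ at the two ends of $I$, with $|x|\vee|x'|\le c'b$. Consider the characteristic function of the contribution of $I$ to $L$. Bound the phase by one on the first and on the last third of $I$, and use \eqref{contr} on the middle third. For $|\theta|\le1$, its modulus is then at most
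\[
\frac{\|\psi_{x,\lfloor|I|/3\rfloor}\|_\omega\ \|\sT_\theta\|^{\lfloor|I|/(3T)\rfloor}\ \|\psi_{x',\lfloor|I|/3\rfloor}\|_\omega}{\psi_{x,|I|}(x')}\le Ce^{-c\theta^2b}.
\]
By Esseen's concentration inequality, $\{L\in J\}$ has probability at most $Cb^{-1/2}$ given the path outside the interior of $I$.

A given $X_i$ leaves $B(0,c'b)$ with probability at most $Ce^{-c'b}$, whereas the weight in $\nu_J$ is at most $C\sqrt b\,e^{4\delta b}$. For $\delta$ small, such events account for the term $e^{-cb}$. We are left with
\[
C\,\tE\big[(f(X_0)f(X_n))^{-1};\ \mathcal B,\ |X_0|\vee|X_n|\le\delta b\big].
\]
For (a), we use H\"older's inequality with exponents $3/2$ and $3$. The joint density of $(X_0,X_n)$ is at most $3\,\omega\otimes\omega$ on this set, and $\ip{f^{-3/2},\omega}\le C$. For (b), take $I=[0,\eps n]$, and assume as above that the positions at times $\eps n$ and $(1-\eps)n$ lie in $B(0,c'b)$. Given the path between these times, $X_0$ and $X_n$ are independent, with densities at most $3\omega$ on $B(0,\delta b)$. The weight thus has bounded conditional mean.
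\end{proof}

\begin{thebibliography}{99}

\bibitem{A08} Asselah, A., {\em Large deviations estimates for self-intersection local times for simple random walk in $\Z^3$.} Probab. Theory Related Fields 141 (2008), 19--45; arXiv:math/0602074.

\bibitem{A10} Asselah, A., {\em Shape transition under excess self-intersections for transient random walk.} Ann. Inst. H. Poincar\'e Probab. Statist. 46 (2010), 250--278.

\bibitem{BK} Becker, M., K\"onig, W., {\em Self-intersection local times of random walks: exponential moments in subcritical dimensions.} arXiv:1007.4069.

\bibitem{Bolt} Bolthausen, E., {\em Laplace approximations for sums of independent random vectors.} Probab. Theory Related Fields 72 (1986), 305--318.

\bibitem{BDT} Bolthausen, E., Deuschel, J.-D., Tamura, Y., {\em Laplace approximations for large deviations of nonreversible Markov processes. The nondegenerate case.} Ann. Probab. 23 (1995), 236--267.

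\bibitem{BKM} Bolthausen, E., K\"onig, W., Mukherjee, C., {\em Mean-field interaction of Brownian occupation measures II: a rigorous construction of the Pekar process.} Comm. Pure Appl. Math. 70 (2017), 1598--1629.

\bibitem{BP} Br\'ezin, E., Parisi, G., {\em Exponential tail of the electronic density of levels in a random potential.} J. Phys. C 13 (1980), L307.

\bibitem{Cardy} Cardy, J., {\em Electron localisation in disordered systems and classical solutions in Ginzburg--Landau field theory.} J. Phys. C 11 (1978), L321.

\bibitem{CFL} Carlen, E., Frank, R., Lieb, E., {\em Stability estimates for the lowest eigenvalue of a Schr\"odinger operator.} Geom. Funct. Anal. 24 (2014), 63--84; arXiv:1301.5032.

\bibitem{CLM} Castell, F., Laurent, C., M\'elot, C., {\em Exponential moments of self-intersection local times of stable random walks in subcritical dimensions.} arXiv:1205.4917.

\bibitem{CGNT} Chang, S.-M., Gustafson, S., Nakanishi, K., Tsai, T.-P., {\em Spectra of linearized operators for NLS solitary waves.} SIAM J. Math. Anal. 39 (2007), 1070--1111.

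\bibitem{Chen} Chen, X., {\em Random walk intersections: large deviations and related topics.} Math. Surveys Monogr. 157, AMS, 2010.

\bibitem{Konig} K\"onig, W., {\em Upper tails of self-intersection local times of random walks: survey of proof techniques.} arXiv:1011.3125.

\bibitem{KT} Kusuoka, S., Tamura, Y., {\em Precise estimate for large deviation of Donsker--Varadhan type.} J. Fac. Sci. Univ. Tokyo Sect. IA Math. 38 (1991), 533--565.

\bibitem{Kwong} Kwong, M.K., {\em Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\R^n$.} Arch. Rational Mech. Anal. 105 (1989), 243--266.

\bibitem{Laurent} Laurent, C., {\em Large deviations for self-intersection local times in subcritical dimensions.} Electron. J. Probab. 17 (2012), no. 21.

\bibitem{LL} Lawler, G., Limic, V., {\em Random walk: a modern introduction.} Cambridge University Press, 2010.

\bibitem{LZ} Lyons, T., Zheng, W., {\em A crossing estimate for the canonical process on a Dirichlet space and a tightness result.} Ast\'erisque 157--158 (1988), 249--271.

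\bibitem{Nagaev} Nagaev, S.V., {\em Some limit theorems for stationary Markov chains.} Theory Probab. Appl. 2 (1957), 378--406.

\bibitem{Park} Park, J., {\em Asymptotics of Brownian occupation measures with unusually large intersections.} Preprint 2026, arXiv:2604.08127.

\bibitem{Rio} Rio, E., {\em Moment inequalities for sums of dependent random variables under projective conditions.} J. Theoret. Probab. 22 (2009), 146--163.

\bibitem{Wein} Weinstein, M., {\em Modulational stability of ground states of nonlinear Schr\"odinger equations.} SIAM J. Math. Anal. 16 (1985), 472--491.

\bibitem{Yor} Yor, M., {\em Renormalisation et convergence en loi pour les temps locaux d'intersection du mouvement brownien dans $\R^3$.} S\'eminaire de Probabilit\'es XIX, Lecture Notes in Math. 1123, Springer, 1985.

\end{thebibliography}
\end{document}
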